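# Finite generation for stably dualizable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a topological group with finite-dimensional Morava $K(n)$-homology, that is, a $K(n)$-locally stably dualizable group in the sense of Rognes. We prove, for all heights $n\ge1$ and all primes $p\ge5$, that the Morava $E$-theory of $BG$ is Noetherian. It is a finite module over a power series subring, with one variable for each odd primitive generator of $K(n)_*(G)$. This is the chromatic counterpart of the finite generation theorems of Venkov, Evens and Dwyer–Wilkerson.

The proof constructs an even representation of $G$ that replaces the flag manifold. As an application we determine the groups $G$ for which the norm map is always an equivalence. We also answer, at odd primes, a question of Rognes: a space with finite-dimensional $K(n+1)$-homology has finite-dimensional $K(n)$-homology.

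**Contents**

1. Introduction
2. The Bockstein spectral sequence
3. An even representation
4. Finite generation
5. Norm maps and change of height

## 1. Introduction

### 1.1. The cohomology of classifying spaces

The classifying space of a small group is usually infinite-dimensional, but its cohomology ring is expected to be finitely generated. There are three classical theorems of this kind.

The first concerns a compact Lie group $G$. Venkov [Ve59] embedded $G$ in a unitary group and showed that $H^*(BG;\mathbb F_p)$ is finite over the ring of Chern classes. Evens [Ev61] gave an algebraic proof for finite groups.

The second concerns an arbitrary topological group with finite mod $p$ homology. Here no unitary representation is given. Finite generation of $H^*(BG;\mathbb F_p)$ is the main theorem of Dwyer and Wilkerson [DW94], who introduced $p$-compact groups and their maximal tori in order to prove it.

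The third concerns finite group schemes, and is due to Friedlander and Suslin [FS97]. Drupieski [Dr16] extended it to finite supergroup schemes.

### 1.2. Chromatic finiteness

Fix a prime $p$ and a height $n\ge1$. Rognes [Ro08] calls a topological group $G$ *$K(n)$-locally stably dualizable* if $K(n)_*(G)$ is finite-dimensional over $K(n)_*$. This class contains the compact Lie groups and the $p$-compact groups. It also contains groups with infinite mod $p$ homology, such as $K(\mathbb Z/p,q)$. Rognes proved Poincaré duality for these groups, and proposed them as the basis of a chromatic version of the Dwyer–Wilkerson theory. In that proposal a finiteness property of $K(n)^*(BG)$ has to be assumed [Ro08, 2.4.6].

We prove the chromatic finite generation theorem. Let $E$ be Morava $E$-theory of height $n$, with residue field $k=\mathbb F_{p^n}$, and let $K$ be the associated $2$-periodic Morava $K$-theory. The *rank* $\ell$ of $G$ is the dimension of the space of odd primitives in $K_*(G)$.

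**Theorem.** *Let $p\ge5$, and let $G$ be a $K(n)$-locally stably dualizable group of rank $\ell$. Then $E^*(BG)$ is a finitely generated module over a power series subring*
$$E^*[[x_1,\dots,x_\ell]]\subset E^*(BG).$$
*In particular, $E^0(BG)$ is a complete Noetherian local ring of dimension $n+\ell$. Likewise, $K^*(BG)$ is finite over a subring $K^*[[x_1,\dots,x_\ell]]$.*

See Theorem 4.4.1, which allows arbitrary dualizable coefficients. Since every loop space is equivalent to a topological group, the theorem applies to every connected space $X$ for which $K(n)_*(\Omega X)$ is finite-dimensional. Nothing is assumed about ordinary homology or homotopy groups.

The closest earlier results concern special classes of groups. Ravenel [Ra82] proved that $K(n)^*(BG)$ is finite-dimensional for finite $G$. The ambidexterity theorem of Hopkins and Lurie [HL13] gives the same conclusion when $\pi_*(G)$ is finite. Venkov's argument applies when $G$ has a suitable unitary representation, and the bar spectral sequence collapses when $K(n)_*(G)$ is exterior. The related work of Jeanneret–Osse [JO99] and Bauer [Ba08] on the Eilenberg–Moore spectral sequence assumes a finiteness condition on the base space. We know of no earlier result for general $G$.

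Drupieski's theorem does show that the initial term of the spectral sequence
$$\operatorname{Ext}_{K_*(G)}(K_*,K_*)\Longrightarrow K^*(BG)$$
is finitely generated. But there could be infinitely many differentials, with no power of a given generator surviving them all. The problem is to construct classes on $BG$, without the help of a unitary representation or a maximal torus.

### 1.3. A replacement for the flag manifold

In Chapter 2 we show that $K_*(G)$ is the semidirect product of an exterior algebra and the group algebra of a finite group scheme $\Gamma$. The same holds on each page of a Bockstein spectral sequence. This adapts Browder's method of infinite implications [Br61] to a periodic setting, where arguments by degree are unavailable.

In Chapter 3 we lift the regular representation of $\Gamma$ to an action of $G$ on a free $E$-module $V$ with even generators. See Theorem 3.3.1. A model to keep in mind is the action of $PU(p)$ on $E\wedge\mathbb{CP}^{p-1}_+$. We construct $V$ rationally, and then carry it backwards through the Bockstein spectral sequence, undoing one décalage at a time.

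In Chapter 4 we obtain the classes $x_i$ as traces of endomorphisms of iterated extended powers of $V$. We use an idea of Carmeli, Schlank and Yanovski [CSY22]: in the $K(n)$-local category, the extended $p$-th power lowers the $p$-adic valuation of a rank that is divisible by $p$.

### 1.4. Applications

In Chapter 5 we show that Rognes' norm map is an equivalence for all spectra with $G$-action if and only if $K(n)_*(G)$ is concentrated in even degrees. This happens if and only if $K(n)_*(BG)$ is finite-dimensional. See Theorem 5.1.1.

We also prove that
$$\dim K(n)_*(X)\le\dim K(n+1)_*(X)$$
for every space $X$ and every odd prime. See Theorem 5.2.1. This answers the question in [Ro08, 2.2.5] at those primes. It follows that a group which is stably dualizable at one height satisfies the hypothesis of the main theorem at all lower positive heights.

We do not prove the main theorem for $p=2$ or $3$. The prime is assumed odd throughout, and the stronger assumption $p\ge5$ enters only through Lemma 2.2.1.

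## 2. The Bockstein spectral sequence

### 2.1. Coefficients

We work with $\infty$-categories. Rings and algebras are $\mathbb E_1$ unless otherwise stated. Polynomial extensions are formed with spherical monoid algebras, so they preserve $\mathbb E_\infty$ structures. A filtered spectrum is a graded $S[\tau]$-module, where $\tau$ lowers the weight by one, and $\operatorname{gr}$ is reduction modulo $\tau$. We regard $2$-periodic graded modules as $\mathbb Z/2$-graded.

Write $E_*=W(k)[[u_1,\dots,u_{n-1}]][u^{\pm1}]$, $u_0=p$ and $\mathfrak m=(u_0,\dots,u_{n-1})$. At an odd prime, the quotient of an even $\mathbb E_\infty$ ring by a regular sequence admits an algebra structure with homotopy commutative product [St99, 2.6], [An08, §3]. Fix such a structure on
$$Q=E[t_0,\dots,t_{n-1}]/(t_0-u_0,\dots,t_{n-1}-u_{n-1}).$$

**Definition 2.1.1.** We use three base changes of $Q$ along $\mathbb E_\infty$ maps out of $E[t_0,\dots,t_{n-1}]$.

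1. The map to $E$ with $t_i\mapsto0$ gives $K$, with $K_*=k[u^{\pm1}]$.
2. The map to $E[\tau,w_0,\dots,w_{n-1}]$ with $t_i\mapsto\tau w_i$ gives a complete filtered ring $\mathcal E$. Here each $w_i$ has weight one. The homotopy of $\mathcal E$ is the $\mathfrak m$-adic filtration of $E_*$, and $\operatorname{gr}\mathcal E=K[w_0,\dots,w_{n-1}]$.
3. The map to $E'=E[t,s_1,\dots,s_{n-1}]_{(\mathfrak m,t)}$ with $t_0\mapsto t$ and $t_i\mapsto ts_i$ gives a ring $O$.

The ring $O_0=\pi_0O$ is the discrete valuation ring of the $\mathfrak m$-adic order function on $E_0$. It has uniformizer $t=p$ and residue field $\kappa=k(s_1,\dots,s_{n-1})$. The $E$-algebra $L=O[1/t]$ is the localization of $E$ at the nonzero elements of $E_0$, and is therefore $\mathbb E_\infty$.

Let $\mathcal O=O[w^{\pm1}]$, filtered by putting $\tau=t/w$. There is a map of filtered rings $\mathcal E\to\mathcal O$ with $w_0\mapsto w$ and $w_i\mapsto s_iw$. It is injective on $\pi_*\operatorname{gr}$.

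For a perfect $E$-module $X$, write $K_*X=\pi_*(K\otimes_EX)$. Let $(X_r,d_r)$ be the $r$-th page of the $t$-Bockstein spectral sequence of $O\otimes_EX$. Thus $X_1=K_*X\otimes_k\kappa$, and the pages of the spectral sequence of $\mathcal O\otimes_EX$ are the $X_r[w^{\pm1}]$. By the Künneth theorem, $X\mapsto(X_r,d_r)$ is symmetric monoidal on the homotopy category.

**Convention 2.1.2.** Until Section 5.2 we assume that $p\ge5$ and that $G$ is a $K(n)$-locally stably dualizable group. Put
$$H=L_{K(n)}(E\wedge G_+),\qquad B=F(G_+,E).$$
These are mutually dual perfect $E$-modules [HS99, 8.6]. Hence $H_r$ and $B_r$ are mutually dual finite-dimensional differential Hopf superalgebras over $\kappa$, and $B_r$ is graded commutative.

### 2.2. Browder's formula

The following formula is classical in ordinary cohomology [Br61], [May70]. It needs a proof here because $O$ is not an $\mathbb E_\infty$ ring.

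**Lemma 2.2.1.** *Let $y\in B_r$ be even, and let $x=d_ry$. Then*
$$d_{r+1}[y^p]=[y^{p-1}x]\quad\text{in }B_{r+1}.$$

*Proof.* For an $S_{(p)}[t]$-module $X$, put
$$D'X=(EC_p^{(2)})_+\wedge_{C_p}X^{\otimes p}.$$
Here the tensor power is over $S_{(p)}[t]$, and $EC_p^{(2)}$ is the standard $2$-skeleton. Let $R=O\otimes_EB$. We first extend the $p$-fold product of $R$ to a map $D'R\to R$.

Since $B$ is $\mathbb E_\infty$, it suffices to make this extension for $O$, working over $E'$. The $p$-fold product of $O$ is a $\Sigma_p$-invariant class in $\pi_0\Phi$, where $\Phi=F_{E'}(O^{\otimes p},O)$. The obstruction to extending it over the $2$-skeleton of $E\Sigma_p$ lies in $H^2(\Sigma_p;\pi_1\Phi)$.

Now $\pi_*\Phi$ is the $p$-th tensor power of the free graded $O_*$-module $\pi_*F_{E'}(O,O)$. It is therefore a sum of trivial modules, sign modules, and modules induced from subgroups of order prime to $p$. The last kind has no higher cohomology. The first two kinds have no $H^2$, because the normalizer of $C_p$ acts on $H^2(C_p;O_0)$ by a character of order $p-1>2$. So the obstruction vanishes, and we may restrict the extension to $C_p$.

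Represent $y$ by a map $M=\Sigma^{-1}S_{(p)}[t]/t^r\to R$ whose restriction to the bottom cell represents $x$. The chains of $M$ are free over $\mathbb Z_{(p)}[t]$ on $y$ and $x$, with $dy=t^rx$. Write $t^r\delta$ for the differential on their $p$-th tensor power. Let $\gamma$ generate $C_p$, let $N=1+\gamma+\dots+\gamma^{p-1}$, and write $N-p=(\gamma-1)\phi$ in $\mathbb Z[C_p]$. The cells of $EC_p^{(2)}$ satisfy $de_1=e_0(\gamma-1)$ and $de_2=e_1N$.

Put $a_0=y^{\otimes p}$ and $a_1=x\otimes y^{\otimes(p-1)}$, so that $\delta a_0=Na_1$. Then $N\delta a_1=0$. The chains of $M^{\otimes p}$ in degree $-2$ form a free $C_p$-module, so $\delta a_1=(\gamma-1)a_2$ for some $a_2$. The chain
$$c=e_0\otimes a_0-t^re_1\otimes\phi a_1-t^{2r}e_2\otimes a_2$$
of $D'M$ has boundary
$$dc=pt^r\,e_0\otimes a_1-pt^{2r}\,e_1\otimes a_2-t^{3r}\,e_2\otimes\delta a_2.$$
After setting $p=t$, this is congruent to $t^{r+1}e_0\otimes a_1$ modulo $t^{r+2}$. This proves the formula in the homology Bockstein spectral sequence of $X=D'M/(t-p)$.

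The spectrum $X$ is $(-p)$-connective, and $2p-3>p$. Hence the Hurewicz maps for $X$ and all $X/t^j$ are isomorphisms in degrees $\le0$, and the formula holds in homotopy. Finally, $t-p$ acts by a null map on $R$, so $D'M\to D'R\to R$ extends to $X$. The formula for $R$ follows by naturality. $\square$

### 2.3. Differential Hopf algebras

**Lemma 2.3.1.** *Let $A$ be a finite-dimensional commutative differential Hopf superalgebra over a field of characteristic $p$. Suppose that $y^{p-1}dy$ is a boundary for every even $y\in A$. Then no nonzero even primitive of the dual $A^*$ is a boundary.*

*Proof.* The map $y\mapsto[y^{p-1}dy]$ is additive and Frobenius semilinear, so we may assume that the field is algebraically closed.

The even primitive boundaries are closed under $p$-th powers, since $h=d\eta$ implies $h^p=d(h^{p-1}\eta)$. Suppose that one of them is nonzero. The $p$-th power is a semilinear endomorphism of the span of its iterated $p$-th powers. We therefore find a nonzero even primitive boundary $h$ with $h^p=0$ or $h^p=h$.

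The derivation $\partial=(1\otimes h)\Delta$ of $A$ commutes with $d$ and satisfies $\epsilon\partial=h$. Both $\partial$ and $d$ preserve the local factor of $A$ at the counit $\epsilon$, and we work in that factor. We will find a cycle $z$ with $h(z)\ne0$, which is impossible if $h$ is a boundary.

Suppose that $h^p=0$, so that $\partial^p=0$. Choose an even $b$ with $\epsilon(b)=0$ and $h(b)=1$. Then $c=\partial^{p-1}(b^{p-1})$ is a unit killed by $\partial$. Hence $y=c^{-1}\partial^{p-2}(b^{p-1})$ satisfies $\partial y=1$. Write $y^{p-1}dy=da$ and apply $\partial^{p-1}$. Since $\partial(dy)=0$, we obtain
$$-dy=d(\partial^{p-1}a).$$
Thus $z=y+\partial^{p-1}a$ is a cycle with $\partial z=1$.

Suppose that $h^p=h$. Then $A$ is the sum of the eigenspaces of $\partial$. There is an even eigenvector $y$ with eigenvalue $j\ne0$ and $\epsilon(y)=1$.

By hypothesis, $a^i\,da$ is a boundary for every even $a$ and every $i\ge0$. The geometric series then shows that $c^{-1}dc$ is a boundary for every even unit $c$. Let $C$ be the even part of $\ker\partial$. If the unit $c$ is an eigenvector, then $c^{-1}dc$ has eigenvalue zero, and so it lies in $dC$.

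In particular, $c\mapsto c^{-1}dc$ is a homomorphism of smooth algebraic groups $C^\times\to dC$. Its derivative is the surjection $d\colon C\to dC$, and its target is connected. It is therefore surjective. Choose $c\in C^\times$ with $c^{-1}dc=y^{-1}dy$. Then $z=y/c$ is a cycle, and $h(z)=j\epsilon(z)\ne0$. $\square$

### 2.4. The structure of the pages

Let $A$ be a finite-dimensional cocommutative Hopf superalgebra over a field $F$ of characteristic different from $2$. The quotient of $A^*$ by the ideal generated by its odd part is the coordinate ring $F[\Gamma]$ of a finite group scheme. Let $\underline A=F[\Gamma]^*\subset A$, and let $\mathfrak a\subset A$ be the space of odd primitives. Masuoka's decomposition theorem [Ma05, 3.6 and 4.5] says that the ordered square-free monomials in a basis of $\mathfrak a$ form a basis of $A$ over $\underline A$. In particular,
$$\dim A=2^{\dim\mathfrak a}\dim\underline A.\tag{2.4.1}$$

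We call $A$ *split* if the elements of $\mathfrak a$ anticommute. They then generate an exterior algebra $\Lambda$, and $A=\Lambda\rtimes\underline A$. Dually,
$$A^*=F[\Gamma]\otimes\Lambda[\xi_1,\dots,\xi_m],\qquad \Delta\xi_i=\xi_i\otimes1+\sum_j\rho_{ij}\otimes\xi_j,\tag{2.4.2}$$
where $m=\dim\mathfrak a$ and $(\rho_{ij})$ is the representation of $\Gamma$ on $\mathfrak a$. The derivations $(a\otimes1)\Delta$ for $a\in\mathfrak a$ are the linear combinations of the $\partial/\partial\xi_i$. Their common kernel is $F[\Gamma]$.

We write $\mathfrak a_r$, $\Lambda_r$ and $\Gamma_r$ for these objects when $A=H_r$. Let
$$\bar H=\pi_*(O\otimes_EH)/\text{torsion}.$$
This is a finite free Hopf superalgebra over $O_0$, with $\bar H/p=H_r$ for large $r$.

**Lemma 2.4.3.** *The odd primitives of $\bar H$ anticommute, and they map onto the odd primitives of $\bar H/p$. Hence $\bar H/p$ is split, and $\bar H$ is free over the exterior algebra $\bar\Lambda$ on its odd primitives.*

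*Proof.* Consider the largest even quotient algebra of $\bar H^*$ and the module of odd indecomposables of $\bar H^*$. Both commute with base change. Each has dimension at least as large at the closed point of $\operatorname{Spec}O_0$ as at the generic point. Formula (2.4.1), applied at both points, forces equality. So both modules are free, and odd primitives lift.

The bracket of two odd primitives is an even primitive. It vanishes because $\bar H[1/p]$ is finite-dimensional and has characteristic zero. The last assertion follows from Nakayama's lemma. $\square$

**Proposition 2.4.4.** *The following hold for every $r\ge1$.*

1. *$H_r$ is split, and $d_r\mathfrak a_r=0$.*
2. *As a right differential $\Lambda_r$-module, $H_r$ has a finite filtration whose quotients are free with zero differential.*
3. *The projection $H_r\to\underline H_r$ is a chain map, for the zero differential on the target. The induced map $H_{r+1}\to\underline H_r$ is injective on $\underline H_{r+1}$.*
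4. *$\dim\mathfrak a_r=\ell$.*

*Proof.* Suppose that (1) holds on some page, and use the notation (2.4.2) for $B_r$. Then $d_r$ anticommutes with the $\partial/\partial\xi_i$, so it preserves their common kernel $\kappa[\Gamma_r]$. That kernel is even, so
$$d_r\,\kappa[\Gamma_r]=0.\tag{2.4.5}$$
For the same reason, $f_i=d_r\xi_i$ lies in $\kappa[\Gamma_r]$.

We prove (1) by downward induction, starting from Lemma 2.4.3. Assume it for $r+1$. The classes $[y^p]$, for $y\in B_r$ even, span a purely even subcoalgebra of $B_{r+1}$. It is killed by the derivations associated to $\mathfrak a_{r+1}$, and so it lies in $\kappa[\Gamma_{r+1}]$. By (2.4.5), $d_{r+1}[y^p]=0$. Lemmas 2.2.1 and 2.3.1 now show that no nonzero even primitive of $H_r$ is a boundary.

In particular, $d_r\mathfrak a_r=0$. For $a,a'\in\mathfrak a_r$, the bracket $[a,a']$ is then an even primitive cycle. Its class in $H_{r+1}$ is zero by induction. So it is a boundary, and therefore zero. This proves (1).

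We have seen that $B_r$ is the Koszul complex of the $f_i$ over $\kappa[\Gamma_r]$. The $f_i$ are nilpotent. Indeed, evaluation at a point in each component of $G$ gives chain maps $B_r\to\kappa$, which kill the boundaries. Their common kernel is nilpotent. For $r=1$ this holds because the finite-dimensional ring $K^*(G)$ is detected on a finite complex with the same components as $G$, and it passes to later pages.

Filter $B_r$ by the powers of the nilradical of $\kappa[\Gamma_r]$. The quotients have zero differential. They are free over $\Lambda_r$ acting by right translation, since the matrix $(\rho_{ij})$ is invertible. Dualizing proves (2).

Put $m=\dim\mathfrak a_r$. Applying $d_r$ to (2.4.2) shows that $f\colon\Gamma_r\to\mathbb A^m$ is a cocycle. It is thus the orbit map of the origin for an affine action. Let $\Gamma'$ be the stabilizer. Then $f$ factors as a faithfully flat map to $Z=\Gamma_r/\Gamma'$ followed by a closed immersion.

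Finite group schemes are local complete intersections, and this property descends along faithfully flat maps [Av75]. Near the origin, $Z$ is therefore cut out by a regular sequence of length $m$. By flat base change,
$$B_{r+1}\cong\kappa[\Gamma_r]\otimes_{\kappa[Z]}\operatorname{Tor}^{\kappa[\mathbb A^m]}(\kappa[Z],\kappa)\cong\kappa[\Gamma']\otimes\Lambda[\xi'_1,\dots,\xi'_m],$$
with the $\xi_i'$ odd. So $\Gamma_{r+1}=\Gamma'$ and $\dim\mathfrak a_{r+1}=m$. This proves (3) and (4). $\square$

**Remark 2.4.6.** Since $H_1=K_*H\otimes_k\kappa$, the Hopf algebra $K_*H=K_*(G)$ is split. We write it as $\Lambda\rtimes\underline H$, with $\underline H=k[\Gamma]^*$.

The differential algebra $\pi_*\operatorname{gr}(\mathcal E\otimes_EH)=K_*H[w_0,\dots,w_{n-1}]$ embeds in $H_1[w^{\pm1}]$. So it contains $\Lambda$ as a subalgebra of cycles. The proof of (2) applies to it as well, using the nilradical of $k[\Gamma]$.

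By (4), the rank is also the number of exterior generators of $\pi_*(L\otimes_EB)$. For a compact Lie group or a $p$-compact group it is the usual rank.

## 3. An even representation

### 3.1. Lifting modules

In this section spectra carry any number of weight gradings, and $\alpha$ is a polynomial variable that shifts one of the weights by one. A module is *even* if its odd homotopy groups vanish in all weights. It *has even cells* if it is the colimit of a sequence, starting at zero, whose successive cofibers are free on generators of even degree.

Suppose that $N$ has even cells and $Y$ is even. Then the mapping spectrum $F(N,Y)$ is even, by induction on the cells and the Milnor sequence. If a map $Y\to Y'$ of even modules is injective on homotopy, then its cofiber is even. Hence $F(N,Y)\to F(N,Y')$ is also injective on homotopy.

The next lemma is a form of the usual obstruction theory for realizing modules; compare [PV22]. We give a proof that needs no connectivity assumption.

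**Lemma 3.1.1.** *Let $R$ be an $S[\alpha]$-algebra, and let $N$ be an even $R/\alpha$-module with even cells. Suppose given an $R$-module $U$ with $U/\alpha$ even, and an $R/\alpha$-module map $\iota\colon N\to U/\alpha$ that is injective on homotopy. Then $N\simeq M/\alpha$ for an $\alpha$-complete $R$-module $M$.*

*Proof.* Write $R_j=R/\alpha^j$ and $U_j=U/\alpha^j$, and write $(j)$ for the weight shift of $\alpha^j$. We construct a tower of $R_j$-modules $M_j$ with $R_1\otimes_{R_j}M_j\simeq N$, together with maps $M_j\to U_j$ that reduce to $\iota$. Start with $M_1=N$, and suppose that $M_j$ has been constructed. It is even, since it has a finite filtration by shifts of $N$.

Put $T=S[\alpha]/\alpha^j$ and $T'=S[\alpha]/\alpha^{j+1}$. The fiber of $T\otimes_{T'}T\to T$ is
$$J\simeq\Sigma\,T\otimes_{T'}S(j).$$
Projection to the part of lowest degree in $\alpha$ is a $T\otimes_{T'}T$-linear map $J\to\Sigma S(j)$. For an $R_j$-module $X$ we obtain a natural map
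$$o(X)\colon X\longrightarrow\Sigma J\otimes_TX\longrightarrow\Sigma^2(R_1\otimes_{R_j}X)(j).$$
It is null if $T\otimes_{T'}X\to X$ has a section. This is the case for $X=U_j$.

By adjunction, $o(M_j)$ is a class in $\pi_{-2}F_{R_1}(N,N(j))$. By naturality it is killed by $\iota$. The observation before the lemma shows that it is zero.

Consequently $J\otimes_TM_j\to\Sigma N(j)$ extends over $T\otimes_{T'}M_j$. Let $M_{j+1}$ be the fiber of the adjoint $R_{j+1}$-linear map $M_j\to\Sigma N(j)$. There is a short exact sequence
$$0\to\pi_*N(j)\to\pi_*M_{j+1}\to\pi_*M_j\to0.$$

We claim that $\alpha^j$ acts on $\pi_*M_{j+1}$, up to sign, by reduction to $\pi_*N$ followed by the inclusion. Represent a class of $\pi_*M_j$ by a $T$-linear map from a shift of $T$, and pull back the extension. Suppressing the shift, the pullback is classified by a $T$-linear map
$$T\otimes_{T'}T\simeq T\oplus J\longrightarrow\Sigma N(j).$$
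This map is null on $T$, because $N$ is even. On $J$ it is the projection to $\Sigma S(j)$ followed by the reduction of the chosen class. The pullback is therefore a pushout of the extension $S(j)\to T'\to T$. This proves the claim.

It follows that the periodic complex formed from $\pi_*M_{j+1}$ by the maps $\alpha$ and $\alpha^j$ is exact. The Künneth spectral sequence for $S\otimes_{T'}M_{j+1}$ collapses, and gives $R_1\otimes_{R_{j+1}}M_{j+1}\simeq N$.

The obstruction to lifting $M_{j+1}\to M_j\to U_j$ to $U_{j+1}$ now lies in $\pi_{-1}F_{R_1}(N,U_1(j))=0$. This completes the induction.

Put $M=\lim_jM_j$. The tower is surjective on homotopy. Hence $\alpha$ is injective on $\pi_*M$ with cokernel $\pi_*N$, and $M/\alpha\simeq N$. $\square$

### 3.2. Undoing décalage

We recall décalage in the form given in [BMS19, §5.1] and [Ant24]. A filtered spectrum is connective in the *Beilinson $t$-structure* if $\operatorname{gr}^m$ is $(-m)$-connective for every $m$. This $t$-structure is multiplicative. Its heart is the category of cochain complexes, and a complex $C$ corresponds to its stupid filtration $\sigma C$. If $C$ has zero differential, then $\pi_*\sigma C=C[\tau]$.

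The Beilinson Whitehead tower of a filtered ring $\mathcal F$ is a bigraded $S[\tau,\alpha]$-algebra $\mathbb F$, where $\alpha$ is the map in the tower. It has the following properties.

- The colimit along $\alpha$ is $\mathcal F$.
- The quotient $\mathbb F/\alpha$ is $\sigma A$, where $A=(\pi_*\operatorname{gr}\mathcal F,d_1)$.
- The colimit along $\tau$ is a filtered ring $\operatorname{Dec}\mathcal F$, with the same colimit as $\mathcal F$. Its $r$-th page is the $(r+1)$-st page for $\mathcal F$, with degree $i$ and weight $m$ reindexed to degree $i$ and weight $m+i$.

If $\tau$ is injective on $\pi_*\mathcal F$, then $\pi_*\operatorname{Dec}\mathcal F$ is $\pi_*\mathcal F$ reindexed in the same way.

Now put
$$\mathcal F_0=\mathcal E\otimes_EH,\qquad \mathcal F_1=\mathcal O\otimes_EH,\qquad \mathcal F_{r+1}=\operatorname{Dec}\mathcal F_r\quad(r\ge1).$$
Let $A_r=\pi_*\operatorname{gr}\mathcal F_r$, and let $N_r$ be its quotient by the odd primitives. Thus
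$$A_0=K_*H[w_0,\dots,w_{n-1}],\qquad N_0=\underline H[w_0,\dots,w_{n-1}].$$
For $r\ge1$ we have $A_r=H_r[w^{\pm1}]$ and $N_r=\underline H_r[w^{\pm1}]$, up to reindexing.

**Proposition 3.2.1.** *For every $r\ge0$ there is an $\mathcal F_r$-module $\mathcal V_r$ with $\pi_*\operatorname{gr}\mathcal V_r\cong N_r$ as $A_r$-modules.*

*Proof.* We begin rationally and work backwards.

*The rational module.* The $\mathbb E_\infty$ $L$-algebra $L\otimes_EB$ corepresents a group object. Its local factor at the counit is a localization at an idempotent. Since the identity component is closed under multiplication, this factor corepresents a subgroup object. Dualizing gives a map of augmented $L$-algebras $H^\circ\to L\otimes_EH$.

Finite group schemes in characteristic zero are étale, so $\pi_*H^\circ=\bar\Lambda[1/p]$. Hence
$$V_L=(L\otimes_EH)\otimes_{H^\circ}L$$
has homotopy $\bar N[1/p]$, where $\bar N=\bar H\otimes_{\bar\Lambda}O_0$. By Lemma 2.4.3, $\bar N$ is even and free over $O_0$.

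*Large $r$.* The $O$-module $O\otimes_EH$ is a finite sum of suspensions of $O$ and of modules $O/t^c$. So the filtered spectrum $\mathcal F_1$ is a sum of suspensions of $\mathcal O$ and of $\mathcal O/\tau^c$. Summands of the second kind vanish after finitely many décalages, since they then have zero colimit and zero associated graded. Thus $\pi_*\mathcal F_r=\bar H[w^{\pm1}]$ for large $r$, with the filtration parameter acting as $p/w$.

Let $R$ be the ordinary Whitehead tower of $\mathcal F_r$. Then $R/\alpha$ is the Eilenberg–Mac Lane ring of $\bar H[w^{\pm1}]$. The module $N=\bar N[w^{\pm1}]$ is even. It has even cells, by the Koszul resolution of $O_0$ over $\bar\Lambda$.

Let $U$ be the Whitehead tower of $V_L$, where $V_L$ has the constant filtration. The inclusion $\bar N\subset\bar N[1/p]$ gives the map $N\to U/\alpha$ required by Lemma 3.1.1. The resulting complete module is the Whitehead tower of an $\mathcal F_r$-module with homotopy $\bar N[w^{\pm1}]$. Its associated graded has homotopy $N_r$.

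*From $r+1$ to $r$, for $r\ge1$.* Let $R=\mathbb F_r$ be the Beilinson Whitehead tower of $\mathcal F_r$, and let $N=\sigma N_r$. This is an even module over $R/\alpha=\sigma A_r$.

Let $\Lambda'\subset A_r$ be the exterior $\mathbb F_p$-algebra on a homogeneous basis of $\mathfrak a_r$. By Proposition 2.4.4(2), $\sigma A_r$ has a finite filtration by free right $\sigma\Lambda'$-modules. Its tensor product with $\sigma\mathbb F_p$ therefore lies in the heart, and
$$N\simeq\sigma A_r\otimes_{\sigma\Lambda'}\sigma\mathbb F_p.$$
The Koszul resolution shows that $N$ has even cells.

The map $N\to N[\tau^{-1}]$ is injective on homotopy. Its target corresponds to a $\operatorname{gr}\mathcal F_{r+1}$-module $Y$ with $\pi_*Y=N_r$. A finite-dimensional Hopf algebra is free over each Hopf subalgebra. So Proposition 2.4.4(3) gives an isomorphism of $A_{r+1}$-modules $N_{r+1}^{\oplus a}\cong\pi_*Y$, for some $a$.

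This isomorphism is realized by a map. Indeed, the universal coefficient spectral sequence for maps $\operatorname{gr}\mathcal V_{r+1}\to Y$ starts with
$$\operatorname{Ext}_{A_{r+1}}(N_{r+1},\pi_*Y)=\pi_*Y\otimes\operatorname{Sym}(\mathfrak a_{r+1}^*).$$
This is concentrated in even total degrees, so the spectral sequence collapses.

Thus $N[\tau^{-1}]\simeq U/\alpha$, where $U=\mathcal V_{r+1}^{\oplus a}[\tau^{\pm1}]$ is an $R$-module through $R[\tau^{-1}]$. Lemma 3.1.1 gives an $\alpha$-complete $R$-module $M$ with $M/\alpha\simeq\sigma N_r$. Let $\mathcal V_r$ be its colimit along $\alpha$.

In filtration weight $m$ and at stage $j$ of the tower, $M/(\tau,\alpha)$ has homotopy only in degree $j-m$. Since $M/\tau$ is $\alpha$-complete, it is a reindexed Whitehead tower of $\operatorname{gr}\mathcal V_r$. Hence $\pi_*\operatorname{gr}\mathcal V_r\cong N_r$.

*The case $r=0$.* By Remark 2.4.6, the same argument shows that $\sigma N_0$ has even cells over $\sigma A_0$. Take the module $U$ used for $r=1$, and restrict it along $\mathbb F_0\to\mathbb F_1$. The composite
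$$\sigma N_0\to\sigma N_1\to U/\alpha$$
is injective on homotopy. We conclude as before. $\square$

### 3.3. The representation

**Theorem 3.3.1.** *There is an $H$-module $V$, free over $E$ on finitely many even generators, with*
$$K_*V\cong K_*H\otimes_\Lambda k=\underline H$$
*as $K_*H$-modules.*

*Proof.* Complete $\mathcal V_0$, which does not change its associated graded. That associated graded is even, so $\pi_*\mathcal V_0\to N_0$ is surjective. Lift a basis of $\underline H$ to weight zero. The resulting map from a finite free $\mathcal E$-module to $\mathcal V_0$ is an equivalence on $\operatorname{gr}$, and hence an equivalence.

Let $V$ be the weight zero part of $\mathcal V_0$. It is an $H$-module, free over $E$ on the chosen generators. The natural map $K\otimes_EV\to\operatorname{gr}^0\mathcal V_0$ is an equivalence of $K\otimes_EH$-modules. $\square$

## 4. Finite generation

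### 4.1. Equivariant maps

Let $\mathcal C$ be the category of perfect $E$-modules with $G$-action. It is symmetric monoidal under $\otimes=\otimes_E$, all its objects are dualizable, and it contains $V$. In this chapter we call $Z\in\mathcal C$ *even free* if its underlying $E$-module is free on even generators.

For $Z\in\mathcal C$ put $h(Z)=\pi_*(K\otimes Z)^{hG}$. The bar filtration gives a natural spectral sequence
$$\operatorname{Ext}^s_{K_*H}(k,K_*Z)\Longrightarrow h(Z),\tag{4.1.1}$$
compatible with pairings. It is finite-dimensional in each filtration degree. So it converges strongly, and the filtration of $h(Z)$ is complete.

Let $P=\operatorname{Ext}_\Lambda(k,k)$. This is a polynomial ring on $\ell$ generators of filtration one and even total degree. The Koszul resolution of $k$ over $\Lambda$ is a complex of $K_*H$-modules, on which the invariant ring $P^\Gamma$ acts by chain maps. This gives a ring map
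$$P^\Gamma\to\operatorname{Ext}_{K_*H}(k,k)$$
that lifts the inclusion $P^\Gamma\subset P$. Since $\Gamma$ is finite, $P$ is finite over $P^\Gamma$. Choose homogeneous elements $\zeta_1,\dots,\zeta_\ell\in P^\Gamma$ of positive degree such that $P$ is finite and free over $k[\zeta_1,\dots,\zeta_\ell]$.

For $Y\in\mathcal C$ put $M(Y)=h(V^*\otimes Y)$. This is a right module over the filtered ring $R=M(V)=h(\operatorname{End}V)$.

**Lemma 4.1.2.**

1. *For every $Y$, the initial term of (4.1.1) for $M(Y)$ is finite over $k[\zeta_1,\dots,\zeta_\ell]$.*
2. *If $Y$ is even free, then $\operatorname{gr}M(Y)=K_*Y\otimes P$, and $\pi_*(V^*\otimes Y)^{hG}\to M(Y)$ is surjective.*
3. *If $Z$ is even free, then $V\otimes Z$ is equivalent to a sum of copies of $V$.*

*Proof.* By Theorem 3.3.1 the initial term is $\operatorname{Ext}_\Lambda(k,K_*Y)$. This is finite over $P$, which proves (1).

If $Y$ is even free, the initial term is $K_*Y\otimes P$. It lies in even total degrees, so the spectral sequence collapses. Thus the $K(n)$-local $E$-module $(V^*\otimes Y)^{hG}$ has even $K$-homology. Its homotopy is therefore pro-free with reduction $M(Y)$, as in [HS99, 8.4]. This proves (2).

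For (3), $K_*(V\otimes Z)$ is a free $\underline H$-module on which $\Lambda$ acts trivially. By (2), an isomorphism to it from a sum of copies of $K_*V$ lifts to a map in $\mathcal C$. The lift is an equivalence by Nakayama's lemma. $\square$

In particular, $\operatorname{gr}R$ is finite over the central subring $P^\Gamma$. So $R$ is a complete filtered ring with Noetherian associated graded.

### 4.2. Extended powers

For $Z$ even free, put
$$DZ=L_{K(n)}(Z^{\otimes p})_{hC_p}.$$

**Lemma 4.2.1.** *The module $DZ$ is even free. For some $m\ge0$, the rank of $D^mV$ is prime to $p$.*

*Proof.* Let $Z$ have rank $d$. Forgetting the $G$-action, $Z^{\otimes p}$ is a permutation module for $C_p$, with $d$ fixed basis elements and $(d^p-d)/p$ free orbits. Also, $L_{K(n)}(E\wedge BC_{p+})$ is free on $p^n$ even generators. Hence $DZ$ is even free of rank
$$\frac{d^p-d}{p}+p^nd=\frac dp\,(d^{p-1}-1+p^{n+1}).$$
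If $p$ divides $d$, the $p$-adic valuation of this number is one less than that of $d$. $\square$

The next lemma is a form of Tate vanishing for $C_p$ [GS96]. Let $\Sigma$ be the unit sphere in the sum of $p^n$ copies of the standard complex character of $C_p$. It is a finite free $C_p$-complex.

**Lemma 4.2.2.** *Let $Y\in\mathcal C$ have an action of $C_p$. Then*
$$K\otimes(\Sigma_+\wedge_{C_p}Y)\longrightarrow K\otimes Y_{hC_p}$$
*has a natural section.*

*Proof.* The Euler class of the representation vanishes in $K^*(BC_p)=K^*[e]/e^{p^n}$. Hence $K\wedge\Sigma_+\to K$ has a section as a map of $K$-modules with $C_p$-action. Tensor with $Y$ and take homotopy orbits. $\square$

**Proposition 4.2.3.** *The module $K$, with trivial $G$-action, lies in the thick tensor ideal of $\mathcal C$ generated by $V$.*

*Proof.* Suppose that $Z$ is even free and that $K\otimes Z$ lies in the ideal. Then so does $K\otimes(\Sigma_+\wedge_{C_p}Z^{\otimes p})$, by induction on the cells of $\Sigma$. By Lemma 4.2.2, so does $K\otimes DZ$.

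Thus the ideal contains $K\otimes Z$ for $Z=D^mV$. The composite $E\to Z\otimes Z^*\to E$ is multiplication by the rank on the underlying module, so it is an equivalence. Hence $K$ is a retract of $K\otimes Z\otimes Z^*$. $\square$

### 4.3. Symbols and traces

By Lemma 4.1.2, $V$ has many equivariant endomorphisms, and their traces lie in $E^0(BG)$. The expected leading term of such a trace is multiplied by the rank of $V$, which may be divisible by $p$. We therefore pass to $D^mV$, keeping track of leading terms.

**Definition 4.3.1.** Let $Z$ be even free, and let $\zeta\in P^\Gamma$ be homogeneous of degree $s$. An endomorphism $g$ of $Z$ in $\mathcal C$ *has symbol $\zeta$* if the image of $1\otimes g$ in $h(\operatorname{End}(V\otimes Z))$ has filtration at least $s$, with class $\zeta\cdot1$ in $\operatorname{gr}^s$.

**Proposition 4.3.2.**

1. *Every homogeneous $\zeta\in P^\Gamma$ is the symbol of an endomorphism of $V$.*
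2. *If $g$ has symbol $\zeta$, then $\operatorname{tr}(g)\in E^0(BG)$, regarded as an endomorphism of $E$, has symbol $\operatorname{rank}(Z)\cdot\zeta$.*
3. *If $g$ has symbol $\zeta$, then $(Dg)^q$ has symbol $\zeta^{pq}$ for all sufficiently large powers $q$ of $p$.*

*Proof.* By Lemma 4.1.2(2) there is an endomorphism $z$ of $V$ whose image in $R$ has leading term $\zeta\cdot1$. By naturality of (4.1.1), tensoring $z$ on either side with an identity map preserves this leading term. This proves (1). For (2), apply naturality to the partial trace $\operatorname{End}(V\otimes Z)\to\operatorname{End}V$.

For (3), let $Y=V\otimes Z^{\otimes p}$, and consider its $C_p$-equivariant endomorphism
$$\nu=1\otimes g^{\otimes p}-z^p\otimes1.$$
Forgetting the $C_p$-action, each of the two terms is a product of $p$ endomorphisms with leading term $\zeta\cdot1$. Hence $\nu$ raises the filtration of $M(Y)$ by at least $c=ps+1$.

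We use good filtrations on finitely generated $R$-modules, meaning quotients of the filtrations of finite filtered free modules. Any two good filtrations on a module differ by a bounded shift. Since $R$ is complete and $\operatorname{gr}R$ is Noetherian, good filtrations induce good filtrations on submodules.

Say that a finitely generated $R$-module with an $R$-linear endomorphism $\nu$ has property $(*)$ if there is a constant $C$ such that
$$\nu^jF^i\subset F^{\,i+jc-C}\qquad\text{for all }i\text{ and all }j\ge0.$$
This does not depend on the good filtration, and it passes to $\nu$-stable subquotients.

It also passes to extensions. To see this, choose a filtered $k$-linear splitting. Then $\nu$ is triangular, with diagonal entries $\nu'$ and $\nu''$, and its off-diagonal entry $\beta$ lowers filtration by a bounded amount. The off-diagonal entry of $\nu^j$ is
$$\sum_{a+b=j-1}(\nu')^a\,\beta\,(\nu'')^b,$$
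and each summand satisfies the required estimate with one constant.

The module $M(Y)$ has property $(*)$. By induction on the cells of $\Sigma$, so does $M(\Sigma_+\wedge_{C_p}Y)$. By Lemma 4.2.2, so does its quotient $M(V\otimes DZ)$, on which $\nu$ acts as $1\otimes Dg-z^p\otimes1$.

By Lemma 4.1.2(3), this last module is filtered free over $R$, and its filtered endomorphism ring is $h(\operatorname{End}(V\otimes DZ))$. That ring has characteristic $p$, and the two terms of $\nu$ commute. Therefore
$$1\otimes(Dg)^q-z^{pq}\otimes1=\nu^q$$
has filtration at least $q(ps+1)-C$. For $q>C$ this exceeds $pqs$, which proves (3). $\square$

### 4.4. The finite generation theorem

**Theorem 4.4.1.** *Let $p\ge5$, and let $G$ be a $K(n)$-locally stably dualizable group of rank $\ell$. There are classes $x_1,\dots,x_\ell\in\widetilde E^0(BG)$ with the following properties.*

1. *The maps $E_0[[x_1,\dots,x_\ell]]\to E^0(BG)$ and $k[[x_1,\dots,x_\ell]]\to K^0(BG)$ are injective.*
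2. *For every perfect $E$-module $Z$ with $G$-action, $\pi_*Z^{hG}$ is finitely generated over $E_*[[x_1,\dots,x_\ell]]$.*

*In particular, $E^*(BG)$ and $K^*(BG)$ are Noetherian. Their degree zero parts are complete local rings, of Krull dimensions $n+\ell$ and $\ell$.*

*Proof.* Start with an endomorphism of $V$ with symbol $\zeta_i$. Apply Proposition 4.3.2(3) a total of $m$ times, take the trace, and divide by the rank of $D^mV$. This gives a class $x_i\in E^0(BG)$ with symbol $\zeta_i^{q_i}$, for some power $q_i$ of $p$. The symbol has positive degree, so the restriction of $x_i$ to the base point lies in $\mathfrak m$. Subtracting this constant does not change the symbol, and makes $x_i$ a reduced class.

For $Z\in\mathcal C$, each group $\pi_jZ^{hG}$ is the inverse limit of the corresponding groups for the finite stages of the bar filtration. These are finitely generated $E_0$-modules, hence compact, and the $x_i$ act nilpotently on them. Thus $\pi_jZ^{hG}$ is a profinite module over $E_0[[x]]=E_0[[x_1,\dots,x_\ell]]$.

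The module $\operatorname{gr}R=K_*V\otimes P$ is free over $k[\zeta_1^{q_1},\dots,\zeta_\ell^{q_\ell}]$. So $R$ is a nonzero finite free module over $k[[x]]$. It is the reduction of the pro-free $E_*$-module $\pi_*(\operatorname{End}V)^{hG}$, which is therefore finite free over $E_*[[x]]$. The two actions factor through $K^0(BG)$ and $E^0(BG)$. This proves (1).

Let $\mathcal I\subset\mathcal C$ consist of the objects $Y$ such that $\pi_*(Y\otimes Z)^{hG}$ is finitely generated over $E_*[[x]]$ for every $Z$. It is a thick tensor ideal, since $E_*[[x]]$ is Noetherian. Moreover,
$$K\otimes Y\in\mathcal I\quad\Longrightarrow\quad Y\in\mathcal I.\tag{4.4.2}$$
Indeed, $K$ is the Koszul complex on $u_0,\dots,u_{n-1}$. For any $Z$, the quotient $(\pi_*Z^{hG})/u_i$ embeds in $\pi_*(Z/u_i)^{hG}$. So (4.4.2) follows from $n$ applications of Nakayama's lemma for profinite modules.

The spectral sequence for $M(Z)$ is a module over the collapsed spectral sequence for $R$. By Lemma 4.1.2(1), $\operatorname{gr}M(Z)$ is thus a subquotient of a finite module over $k[\zeta_1^{q_1},\dots,\zeta_\ell^{q_\ell}]$. By completeness, $M(Z)$ is finite over $k[[x]]$. This says that $K\otimes V^*\in\mathcal I$.

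By (4.4.2), $V^*\in\mathcal I$. Then $V\in\mathcal I$, as a retract of $V\otimes V^*\otimes V$. Proposition 4.2.3 gives $K\in\mathcal I$, and (4.4.2) gives $E\in\mathcal I$. This proves (2).

The last assertions follow by taking $Z=E$ and $Z=K$. The rings are local because $BG$ is connected. $\square$

**Corollary 4.4.3.** *Let $X$ be a $G$-space with $K(n)_*(X)$ finite-dimensional. Then $E^*(EG\times_GX)$ is a finitely generated $E^*(BG)$-module.*

*In particular, let $G'\to G$ be a homomorphism of stably dualizable groups such that the fiber of $BG'\to BG$ has finite-dimensional $K(n)$-homology. Then $E^*(BG')$ is finite over $E^*(BG)$, and the rank of $G'$ is at most the rank of $G$.*

*Proof.* Apply the theorem to $Z=F(X_+,E)$. For the inequality, compare Krull dimensions. $\square$

## 5. Norm maps and change of height

### 5.1. Tate cohomology

For a $K(n)$-local spectrum $X$ with $G$-action, Rognes constructs a norm map in the $K(n)$-local category,
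$$N\colon(X\wedge S^{adG})_{hG}\longrightarrow X^{hG},$$
where $S^{adG}$ is the invertible dualizing spectrum of $G$. Its cofiber $X^{tG}$ vanishes on the thick subcategory generated by the induced spectra $G_+\wedge W$ [Ro08, 5.2.5].

**Theorem 5.1.1.** *Let $p\ge5$, and let $G$ be a $K(n)$-locally stably dualizable group. The following are equivalent.*

1. *$G$ has rank zero.*
2. *$K(n)_*(G)$ is concentrated in even degrees.*
3. *The norm map is an equivalence for every $X$.*
4. *$K(n)_*(BG)$ is finite-dimensional.*

*Proof.* Conditions (1) and (2) are equivalent because $K_*(G)=\Lambda\rtimes\underline H$.

Assume (1). Then we may take $V=H$. By Proposition 4.2.3 and untwisting, $K\wedge X$ lies in the thick subcategory generated by the induced spectra, for every $X$. Consider the $K(n)$-local spectra $Y$ such that $(Y\wedge X)^{tG}=0$ for all $X$. They form a thick ideal, which contains $K$ and hence $K(n)$.

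For a finite spectrum $F$ of type $n$, the spectrum $L_{K(n)}F$ lies in the thick ideal generated by $K(n)$ [HS99, §8]. So $F\wedge X^{tG}=0$. Since $X^{tG}$ is $K(n)$-local, it vanishes. This proves (3).

Assume (3), and take $X=K$. By the homotopy orbit spectral sequence, the homotopy of the source of the norm map has at most countable dimension. Hence so does $K^*(BG)$. This is the linear dual of $K_*(BG)$, which must therefore be finite-dimensional. This proves (4).

Finally, (4) implies (1) by Theorem 4.4.1(1). $\square$

### 5.2. Change of height

In this section $p$ is any odd prime. Ravenel proved the following inequality for finite spectra [Ra84, 2.11]. Bousfield proved that $K(n+1)$-acyclic spaces are $K(n)$-acyclic [Bo99]; see also Wilson [Wi99]. The inequality for arbitrary spaces is a short consequence of the Boardman–Wilson splitting.

**Theorem 5.2.1.** *For every space $X$ and every $n\ge1$,*
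$$\dim_{K(n)_*}K(n)_*(X)\le\dim_{K(n+1)_*}K(n+1)_*(X)$$
*in $\{0,1,\dots,\infty\}$.*

*Proof.* Let $P(n)$ be the usual $MU$-ring spectrum with $P(n)_*=\mathbb F_p[v_n,v_{n+1},\dots]$. We use two facts.

First, $v_n^{-1}P(n)_*(X)\to K(n)_*(X)$ is surjective [JW75].

Second, $P(n)^q(X)\to K(n)^q(X)$ is surjective for $q\le0$. Indeed, the map from the $q$-th space of $P(n)$ to the $q$-th space of connective Morava $K$-theory has a section for $q\le2p^n$ [BW01], [BW07]. For $q\le0$ the latter space is also the $q$-th space of $K(n)$.

Let $T$ be the $v_n$-completion of $v_{n+1}^{-1}P(n)/(v_{n+2},v_{n+3},\dots)$. It is a $P(n)$-module spectrum with $T/v_n\simeq K(n+1)$. Its coefficient ring is a complete graded discrete valuation ring that contains $\mathbb F_p[v_n,v_{n+1}]$.

We may assume that $K(n+1)_*(X)$ has finite dimension $d$. The module $T^*(X)$ is derived $v_n$-complete, and $T^*(X)/v_n$ embeds in $K(n+1)^*(X)$. Hence $T^*(X)$ is generated by at most $d$ elements.

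Let $a_1,\dots,a_m\in K(n)_*(X)$ be homogeneous and linearly independent. Choose homogeneous classes $\phi_1,\dots,\phi_m\in K(n)^*(X)$ such that the matrix $\langle\phi_i,a_j\rangle$ is invertible. After multiplying by powers of $v_n$, the two facts let us lift all these classes to $\tilde a_j\in P(n)_*(X)$ and $\tilde\phi_i\in P(n)^*(X)$.

The determinant of $\langle\tilde\phi_i,\tilde a_j\rangle$ is nonzero in $K(n)_*$. It is therefore nonzero in $\mathbb F_p[v_n,v_{n+1}]$, and so in $T_*$. Thus the images of the $\tilde\phi_i$ in $T^*(X)$ are linearly independent, and $m\le d$. $\square$

**Corollary 5.2.2.** *A $K(m)$-locally stably dualizable group $G$ is $K(n)$-locally stably dualizable for all $1\le n\le m$. If $p\ge5$, the Morava $E$-theory of $BG$ is Noetherian at each of these heights.*

*Proof.* Combine Theorems 5.2.1 and 4.4.1. $\square$

At odd primes this establishes the chromatic tower of stably dualizable groups proposed in [Ro08, 2.3.6].

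## References

[An08] V. Angeltveit, *Topological Hochschild homology and cohomology of $A_\infty$ ring spectra*, Geom. Topol. 12 (2008).

[Ant24] B. Antieau, *Spectral sequences, décalage, and the Beilinson $t$-structure*, arXiv:2411.09115.

[Av75] L. L. Avramov, *Flat morphisms of complete intersections*, Soviet Math. Dokl. 16 (1975).

[Ba08] T. Bauer, *Convergence of the Eilenberg–Moore spectral sequence for generalized cohomology theories*, arXiv:0803.3798.

[BMS19] B. Bhatt, M. Morrow and P. Scholze, *Topological Hochschild homology and integral $p$-adic Hodge theory*, Publ. Math. IHÉS 129 (2019).

[BW01] J. M. Boardman and W. S. Wilson, *Unstable splittings related to Brown–Peterson cohomology*, in Cohomological methods in homotopy theory, Progr. Math. 196 (2001).

[BW07] J. M. Boardman and W. S. Wilson, *$k(n)$-torsion-free $H$-spaces and $P(n)$-cohomology*, Canad. J. Math. 59 (2007), 1154–1206.

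[Bo99] A. K. Bousfield, *On $K(n)$-equivalences of spaces*, Contemp. Math. 239 (1999).

[Br61] W. Browder, *Torsion in $H$-spaces*, Ann. of Math. 74 (1961).

[CSY22] S. Carmeli, T. M. Schlank and L. Yanovski, *Ambidexterity in chromatic homotopy theory*, Invent. Math. 228 (2022).

[Dr16] C. M. Drupieski, *Cohomological finite-generation for finite supergroup schemes*, Adv. Math. 288 (2016).

[DW94] W. G. Dwyer and C. W. Wilkerson, *Homotopy fixed-point methods for Lie groups and finite loop spaces*, Ann. of Math. 139 (1994).

[Ev61] L. Evens, *The cohomology ring of a finite group*, Trans. Amer. Math. Soc. 101 (1961).

[FS97] E. M. Friedlander and A. Suslin, *Cohomology of finite group schemes over a field*, Invent. Math. 127 (1997).

[GS96] J. P. C. Greenlees and H. Sadofsky, *The Tate spectrum of $v_n$-periodic complex oriented theories*, Math. Z. 222 (1996).

[HL13] M. J. Hopkins and J. Lurie, *Ambidexterity in $K(n)$-local stable homotopy theory*, preprint (2013).

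[HS99] M. Hovey and N. P. Strickland, *Morava $K$-theories and localisation*, Mem. Amer. Math. Soc. 139 (1999), no. 666.

[JO99] A. Jeanneret and A. Osse, *The Eilenberg–Moore spectral sequence in $K$-theory*, Topology 38 (1999).

[JW75] D. C. Johnson and W. S. Wilson, *$BP$ operations and Morava's extraordinary $K$-theories*, Math. Z. 144 (1975).

[Ma05] A. Masuoka, *The fundamental correspondences in super affine groups and super formal groups*, J. Pure Appl. Algebra 202 (2005).

[May70] J. P. May, *A general algebraic approach to Steenrod operations*, Lecture Notes in Math. 168 (1970).

[PV22] P. Pstrągowski and P. VanKoughnett, *Abstract Goerss–Hopkins theory*, Adv. Math. 395 (2022).

[Ra82] D. C. Ravenel, *Morava $K$-theories and finite groups*, Contemp. Math. 12 (1982).

[Ra84] D. C. Ravenel, *Localization with respect to certain periodic homology theories*, Amer. J. Math. 106 (1984).

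[Ro08] J. Rognes, *Stably dualizable groups*, in Mem. Amer. Math. Soc. 192 (2008), no. 898; arXiv:math/0502184. Numbering follows the version of September 2005.

[St99] N. P. Strickland, *Products on $MU$-modules*, Trans. Amer. Math. Soc. 351 (1999).

[Ve59] B. B. Venkov, *Cohomology algebras for some classifying spaces*, Dokl. Akad. Nauk SSSR 127 (1959).

[Wi99] W. S. Wilson, *$K(n+1)$ equivalence implies $K(n)$ equivalence*, Contemp. Math. 239 (1999).
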